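\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\cn}{\cdot\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}

\title[Energy conservation in planar MHD]{Energy Conservation below the Onsager Exponent in Planar Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that weak solutions of the two-dimensional ideal MHD equations with $v,B\in C^\gamma$, $\gamma>1/4$, conserve energy and cross-helicity locally wherever $B\ne0$. Hence the Onsager exponent $1/3$, which Giardi and Sz\'ekelyhidi showed to be sharp in three dimensions for nowhere vanishing magnetic fields, is not the threshold in the plane. The theorem extends to bounded solutions with a guide field whose fourth-order structure function is $O(|h|^\zeta)$ for some $\zeta>1$. In this class anomalous dissipation therefore requires the Iroshnikov--Kraichnan bound $\zeta_4\le1$ and is incompatible with Kolmogorov scaling. The proof filters the equations along the exact field lines, for which the energy flux is quartic rather than cubic. In any dimension we also show that the dissipation is determined by averages along field lines. At $\gamma=1/3$ this makes the Goldreich--Sridhar elongation of eddies a necessary condition for dissipation.
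\end{abstract}
\maketitle

\section{Introduction}

This paper concerns weak solutions of the ideal incompressible magnetohydrodynamic (MHD) equations on the torus $\T^d$, mainly for $d=2$. For a velocity $v$, a magnetic field $B$ and a total pressure $p$, the equations are
\begin{equation}\tag{MHD}\label{mhd}
\begin{cases}
\partial_tv+\ddiv(v\otimes v-B\otimes B)+\nabla p=0,\\
\partial_tB+\ddiv(B\otimes v-v\otimes B)=0,\\
\ddiv v=\ddiv B=0,
\end{cases}
\end{equation}
where $\ddiv(a\otimes b)^i=\partial_j(a^ib^j)$. In the Els\"asser variables $z^\pm=v\pm B$ they become
\begin{equation}\label{elsasser}
\partial_tz^\pm+\ddiv(z^\pm\otimes z^\mp)+\nabla p=0,\qquad \ddiv z^\pm=0.
\end{equation}
Weak solutions are understood in distributions on $\T^d\times(0,T)$, and $p$ has zero spatial mean. Smooth solutions conserve the energy and the cross-helicity,
\[
\mathcal E=\int\bigl(|v|^2+|B|^2\bigr)\,dx,\qquad \mathcal H^\times=\int v\cdot B\,dx .
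\]
For a bounded weak solution, the local failure of these two laws is measured by the distributions
\[
D^\pm=-\partial_t\frac{|z^\pm|^2}2-\ddiv\Bigl(\frac{|z^\pm|^2}2z^\mp+pz^\pm\Bigr).
\]

Caflisch, Klapper and Steele \cite{CKS} proved conservation for $v,B\in C^\gamma$ with $\gamma>1/3$. Giardi and Sz\'ekelyhidi \cite{GS} recently showed that for $d=3$ this exponent cannot be lowered, even among solutions whose magnetic field has no zeros. For $d=2$ and $B\equiv0$ it cannot be lowered either, by the theorem of Giri and Radu \cite{GR}. These results suggest that $1/3$ is also the threshold for planar flows with a magnetic field. Our main theorem shows that it is not.

\begin{theorem}[Main Theorem]\label{main}
Let $\gamma>1/4$ and let $v,B\in C^\gamma(\T^2\times[0,T])$ be a weak solution of \eqref{mhd}. Then $D^+=D^-=0$ in the open set $\{B\ne0\}$. In particular, if $B$ has no zeros, energy and cross-helicity are conserved.
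\end{theorem}

The planar analogue of \cite[Theorem 1.1]{GS} is thus false for every $\gamma\in(1/4,1/3)$. We deduce Theorem~\ref{main} from a statement that allows discontinuities. Write $\delta_hf=f(\cdot+h)-f$. We call $B$ a \emph{guide field} on an open subset of space-time if $B\cdot e\ge c_0$ almost everywhere in it, for some unit vector $e$ and some $c_0>0$.

\begin{theorem}[Fourth-order structure function]\label{besov}
Let $v,B\in L^\infty(\T^2\times(0,T))$ be a weak solution of \eqref{mhd}. Suppose that, for some $\zeta>1$,
\begin{equation}\label{S4}
\int_0^T\!\!\int_{\T^2}\bigl(|\delta_hv|^4+|\delta_hB|^4\bigr)\,dx\,dt\le C|h|^\zeta\qquad(h\in\R^2).
\end{equation}
Then $D^\pm=0$ in every open set on which $B$ is a guide field. If such sets cover $\T^2\times(0,T)$, then $\mathcal E$ and $\mathcal H^\times$ are constant on $[0,T]$.
\end{theorem}

A continuous divergence-free field of zero mean on $\T^2$ always has zeros. These do no harm if they form, for instance, finitely many points or curves moving in a Lipschitz way.

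\begin{corollary}[Null points]\label{nulls}
In Theorem~\ref{main}, suppose that $\gamma<1$ and that $\{B=0\}\subset\T^2\times[0,T]$ has upper box dimension less than $2+\gamma$. Then $D^\pm=0$ everywhere, and $\mathcal E$ and $\mathcal H^\times$ are conserved.
\end{corollary}

By \cite{GS} and \cite{GR}, neither the restriction to $d=2$ nor the restriction to $\{B\ne0\}$ can be removed from Theorem~\ref{main}. We do not prove that the exponent $1/4$ is optimal.

\subsection{Context}
Onsager's exponent comes from a simple count. If increments at scale $\ell$ have size $\delta$, the energy flux through that scale is at most of order $\delta^3/\ell$ \cite{CET,DR}. The count applies to general systems of conservation laws \cite{BGSTW}, and the exact flux law for MHD is cubic as well \cite{PP}.

Iroshnikov \cite{Ir} and Kraichnan \cite{Kr} argued that a magnetic field nevertheless changes the outcome. Counterpropagating Alfv\'en waves meet only briefly, and this should reduce the flux to $\delta^4/(\ell|B|)$. The resulting predictions are the exponent $1/4$, the spectrum $k^{-3/2}$, and the value $\zeta_4=1$ for the exponent of the fourth-order structure function. Goldreich and Sridhar \cite{GoS} argued instead that eddies stretch along the field to the length $\ell^{2/3}$, which restores the cubic flux and the exponent $1/3$.

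The anisotropic construction in \cite{GS} produces three-dimensional solutions with H\"older exponents close to those of either theory. It shows which scalings the equations allow. We address the converse question of which scalings dissipation forces.

\subsection{Consequences for the phenomenological theories}
In the plane, Theorem~\ref{besov} turns the Iroshnikov--Kraichnan value of $\zeta_4$ into an upper bound.

\begin{corollary}[Ideal limit]\label{limit}
Let $(v_n,B_n)$ be smooth solutions on $\T^2\times[0,T]$ of \eqref{mhd} with the additional right-hand sides $\nu_n\Delta v_n$ and $\mu_n\Delta B_n$, where $0<\nu_n,\mu_n\to0$. Assume that the initial data converge in $L^2$. Assume also that, uniformly in $n$, the fields are bounded, $B_n\cdot e\ge c_0>0$, and \eqref{S4} holds with some $\zeta>1$. Then
\[
\int_0^T\!\!\int_{\T^2}\bigl(\nu_n|\nabla v_n|^2+\mu_n|\nabla B_n|^2\bigr)\,dx\,dt\to0 .
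\]
\end{corollary}

For bounded planar flows with a guide field, anomalous dissipation thus excludes the Kolmogorov value $\zeta_4=4/3$, and any intermittency correction of it that stays above $1$. Planar simulations have reported scaling closer to Iroshnikov--Kraichnan than to Kolmogorov \cite{BW,PPC,BS}, although they are not run under these hypotheses.

In three dimensions the cubic flux does not cancel, but it can only be carried by elongated eddies. Choose measurably an integral curve $s\mapsto\Gamma_s(t,x)$ of $B(t,\cdot)$ through each point $x$, and set
\[
\cA_Lf(t,x)=\frac1{2L}\int_{-L}^Lf\bigl(t,\Gamma_s(t,x)\bigr)\,ds .
\]
Let $\varphi_\ell$ be a standard radial mollifier supported in the ball of radius $\ell$.

\begin{theorem}[Critical balance]\label{balance}
Let $d\ge2$ and $0<\gamma\le1/3$, and let $v,B\in C^\gamma(\T^d\times[0,T])$ be a weak solution of \eqref{mhd}. Let $L=L(\ell)=o(\ell^{a})$, where $a=(1-\gamma)(1-2\gamma)/\gamma$. Then, in distributions,
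\begin{equation}\label{avlaw}
D^\pm=\lim_{\ell\to0}\frac14\int\nabla\varphi_\ell(h)\cdot\delta_h(\cA_Lz^\mp)\,|\delta_hz^\pm|^2\,dh .
\end{equation}
Consequently, if $D^\pm\ne0$, then
\begin{equation}\label{coherence}
\liminf_{\ell\to0}\ \ell^{2\gamma-1}\sup_{|h|\le\ell}\|\delta_h\cA_Lz^\mp\|_{L^1(\T^d\times(0,T))}>0 .
\end{equation}
\end{theorem}

For $\gamma=1/3$ we have $a=2/3$. In that case \eqref{coherence} says that the increments of a dissipative solution keep their full size $\ell^{1/3}$ after averaging along field lines over any length $o(\ell^{2/3})$. This is the half $\ell_\parallel\gtrsim\ell^{2/3}$ of critical balance. The other half does not follow from the equations, since the three-dimensional solutions of \cite{MNY} are constant along field lines. We have $a<1$ as soon as $\gamma>1-1/\sqrt2\approx0.293$, so the theorem also gives information on the solutions of \cite{GS}.

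\subsection{Overview of the mathematical literature}
The conservation results of \cite{CKS} were extended to endpoint spaces by Kang and Lee \cite{KL}. To our knowledge, no H\"older exponent below $1/3$ was known to imply energy conservation for all planar solutions with $B\ne0$. Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS} found a different planar rigidity: the mean-square magnetic potential is conserved in the energy class. For the planar Euler equations, conservation below Onsager regularity holds for vanishing viscosity limits with suitable vorticity \cite{CLNS}. Here no approximation procedure is assumed.

On the flexible side, Miao, Nie and Ye \cite{MNY} constructed non-conservative solutions in $C^{1/3-}$ on $\T^3$ by a symmetry reduction. They also obtained solutions in $C^{1/5-}$ on $\T^2$ with nontrivial magnetic field. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} gave the first H\"older continuous examples with nonzero magnetic helicity, and \cite{GS} reached every exponent below $1/3$.

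Our proof uses several existing ideas. That resonant Alfv\'en triads do not change the parallel wave number was observed in \cite{SMM}, and Tronko, Nazarenko and Galtier \cite{TNG} developed the formal planar theory. Charts that straighten the material and magnetic derivatives simultaneously are used for smooth approximations in \cite{GS}; a related null structure lowers the well-posedness threshold in \cite{Gi}. Planar transport equations are reduced to level curves in \cite{BD,ABC}, and a mollifier adapted to the solution is used in \cite{DI}. The double regularity of the pressure, and the improved regularity along coarse trajectories in Section~\ref{sec:balance}, follow \cite{Is,CD}. The new steps are the bound on the pressure force along rough field lines in Section~\ref{sec:force} and the quartic flux estimate in Section~\ref{sec:flux}.

\subsection{AI declaration}
This manuscript was produced by an AI system, with \cite{GS} as its starting point. It has not been formally verified.

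\subsection{Organization of the paper}
Section~\ref{sec:overview} is an informal account of the argument and is not used later. Section~\ref{sec:coords} introduces the coordinates. Sections~\ref{sec:force} and~\ref{sec:flux} contain the estimates, and Section~\ref{sec:conclusion} completes the proofs of the planar results. Theorem~\ref{balance} is proved in Section~\ref{sec:balance}.

\section{Overview of the Proof}\label{sec:overview}

\subsection{Alfv\'en waves and resonances}
Near the state $v=0$, $B=e_1$, perturbations of $z^\pm$ travel with velocity $\mp e_1$. A mode of $z^-$ with wave vector $k$ exchanges energy between two modes of $z^+$, and the exchange oscillates with frequency $2k_1$. Only modes with $k_1=0$ are resonant. In three dimensions they include arbitrary planar Euler flows, and convex integration takes advantage of this. In two dimensions a divergence-free mode with $k_1=0$ is a shear parallel to $B$. Such a shear raises perpendicular frequencies but leaves parallel frequencies unchanged. A filter that acts only along the field should therefore see no cubic flux.

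\subsection{The flux as a pressure work}
In the plane this filter can be defined exactly. The field lines are the level sets of a Lipschitz function $\psi$ which is transported by both $z^+$ and $z^-$. Each line carries a parameter $s$ in which
\[
\partial_t+z^\mp\cn=\partial_t\mp\partial_s .
\]
Convolution $\cS$ in $(t,s)$ at scale $\eps$ commutes with this operator and creates no Reynolds stress. The entire flux is then the pressure work $\int\nabla p\cdot\cS^2z^+$. If the fields oscillate by $\delta$ at scale $\eps$, the pressure oscillates by $\delta^2$. Moreover, $\cS^2z^+$ differs from a divergence-free field by $\delta^2$. The flux should therefore be of order $\delta^4/\eps$.

\subsection{Flowchart of the proof}
The difficulty is that $\cS$ does not smooth across field lines. We must show that the force $\nabla p$, averaged only along a line, still has size $\delta^2/\eps$. The steps are as follows.
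\begin{enumerate}
\item \emph{Normal force.} A normal test field that is smooth along the lines is a gradient up to a harmless error. Incompressibility then gives the bound (Lemma~\ref{basic}).
\item \emph{Tangential force.} We compare the unit tangents of the field lines at consecutive dyadic scales. Their difference is normal up to a quadratic error. Each scale $r$ thus contributes $r^{4\gamma-1}$, which is summable for $\gamma>1/4$ (Lemma~\ref{tangential}).
\item \emph{Energy flux.} The force bound lets us freeze the coefficients of $\cS$. We then estimate the work of the coarse and the fine parts of the pressure separately (Section~\ref{sec:flux}).
\end{enumerate}

\section{Flux Coordinates}\label{sec:coords}

In Sections~\ref{sec:coords}--\ref{sec:flux}, $(v,B,p)$ is as in Theorem~\ref{besov}. Decreasing $\zeta$ if necessary, we assume
\[
\theta:=\zeta/4\in(1/4,1/3).
\]

\subsection{Regularity in space and time}

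\begin{lemma}\label{spacetime}
For space-time shifts $h\in\R^3$,
\begin{equation}\label{incr}
\|\delta_hz^\pm\|_{L^4}\lesssim|h|^\theta,\qquad\|\delta_hp\|_{L^2}\lesssim|h|^{2\theta},
\end{equation}
the norms being taken over the points where the increments are defined. Moreover, $z^\pm\in C([0,T];L^4(\T^2))$.
\end{lemma}

\begin{proof}
Let $\Delta_j$, $j\ge0$, be the spatial Littlewood--Paley projections. By \eqref{S4}, $\|\Delta_jz^\pm\|_{L^4}\lesssim2^{-j\theta}$. The same holds for $z^\pm\otimes z^\mp$, because the fields are bounded. Since the Leray projector is bounded on $L^4$, \eqref{elsasser} gives
\[
\|\nabla_{t,x}\Delta_jz^\pm\|_{L^4}\lesssim2^{j(1-\theta)}.
\]
Summing $\min\{2^{-j\theta},|h|2^{j(1-\theta)}\}$ over $j$ proves the first bound. Interpolation in time gives $\|\Delta_jz^\pm\|_{C_tL^4_x}\lesssim2^{j(1/4-\theta)}$, which is summable.

We have $p=\Pi(z^+,z^-)$ with $\Pi(f,g)=(-\Delta)^{-1}\ddiv\ddiv(f\otimes g)$. The form $\Pi$ is symmetric, and $\Pi(f,g)=(-\Delta)^{-1}\ddiv(g\cn f)$ when $\ddiv g=0$. If $f,g$ are divergence-free with frequencies $2^i\le2^j$, it follows that
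\begin{equation}\label{Pi}
\|\Pi(f,g)\|_{L^2}\lesssim2^{i-j}\|f\|_{L^4}\|g\|_{L^4}.
\end{equation}
For $j-i\le3$ this is the boundedness of Riesz transforms. Otherwise $g\cn f$ has frequency comparable to $2^j$, and we use the second formula. Let $p^j$ be the sum of the terms $\Pi(\Delta_iz^+,\Delta_{i'}z^-)$ with $\max\{i,i'\}=j$. Applying \eqref{Pi} to the factors and to their derivatives gives
\[
\|p^j\|_{L^2}+2^{-j}\|\nabla_{t,x}p^j\|_{L^2}\lesssim2^{-2j\theta}.
\]
As $2\theta<1$, the second bound follows by summation.
\end{proof}

\subsection{The change of variables}
Fix a point near which $B$ is a guide field, and rotate the axes so that $B_1\ge c_0$ there. The induction equation and $\ddiv B=0$ say that the bounded one-form
\[
B_1\,dx_2-B_2\,dx_1+(v_1B_2-v_2B_1)\,dt
\]
is closed. Locally it equals $d\psi$ for a Lipschitz function $\psi$, and $\partial_t\psi+z^\pm\cn\psi=0$. Since $\partial_2\psi\ge c_0$, the map $(t,x_1,x_2)\mapsto(t,x_1,\psi)$ is bi-Lipschitz near the point. Let $Q$ be a small open cube around the image of the point.

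From now on we work in $Q$, with coordinates
\[
y=(\sigma,\psi),\qquad\sigma=(t,x),\qquad x=x_1.
\]
The symbol $\nabla$ denotes $\nabla_y$, and integrals are taken with respect to $dy$. Components of vectors remain Cartesian. The bounds \eqref{incr} persist locally in these coordinates. Indeed, they define real interpolation spaces between $L^q$ and $W^{1,q}$, and both of these spaces are invariant under bi-Lipschitz maps.

Set
\[
\rho=\frac1{B_1},\qquad c=\frac{B_2}{B_1},\qquad m=\frac{v_1}{B_1}.
\]
The physical volume element is $\rho\,dy$. After multiplication by $\rho$, the physical gradient, the physical divergence and $\partial_t+z^-\cn_x$ become, respectively,
\begin{equation}\label{ops}
\begin{gathered}
\cG q=(\rho q_x-cq_\psi,\ q_\psi),\qquad
\cD w=\rho\,\partial_xw_1-c\,\partial_\psi w_1+\partial_\psi w_2,\\
\cT=\rho\,\partial_t+(m-1)\partial_x .
\end{gathered}
\end{equation}
Because $e_1$ and $v$ are divergence-free, we have in distributions
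\begin{equation}\label{compat}
\rho_x=c_\psi,\qquad\rho_t+m_x=0.
\end{equation}
Hence $\int\cG q\cdot w=-\int q\,\cD w$, and $\cT$ is skew-adjoint.

We write $z=z^+$. The proof for $z^-$ is identical, with $m+1$ in place of $m-1$. For compactly supported $q,w\in H^1(Q)$, the system \eqref{elsasser} gives
\begin{equation}\label{weak}
\int z\cdot\cG q=0,\qquad\int z\cdot\cT w=-\int p\,\cD w .
\end{equation}
We define the \emph{pressure force} $F$ by
\[
\langle F,w\rangle=\int z\cdot\cT w .
\]
As a distribution, $F=\cG p$, and in particular $F_2=\partial_\psi p$. However, the definition requires only $\partial_\sigma w\in L^1$, and no regularity of $w$ in $\psi$. Our aim is the identity
\begin{equation}\label{goal}
\int\Bigl(\frac12|z|^2\,\cT\chi+p\,z\cdot\cG\chi\Bigr)=0\qquad\text{for all }\chi\in C_c^\infty(Q).
\end{equation}
It extends to Lipschitz $\chi$ by density, and then states that $D^+=0$ near the chosen point.

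\subsection{Smoothing operations and notation}
Test functions are supported in a compact subset of $Q$ fixed in advance. All scales are so small that the convolutions below keep the supports in a slightly larger compact set. The $L^q$ norm over that set is written $\|\cdot\|_q$, and
\[
\|w\|_{q,r}=\|w\|_q+r\|\partial_\sigma w\|_q .
\]
Implicit constants may depend on these sets, on the solution, on the kernels and on the number of derivatives, but never on the scales. We use three convolutions.
\begin{itemize}
\item $U_r$ and $p_r$ are standard mollifications of $U=(v,B)$ and $p$ in all three variables.
\item $f^{(r)}$ is a standard mollification of $f$ in $\psi$ alone.
\item $\eta_r\star f$ is the convolution in $\sigma$ alone with $\eta_r=r^{-2}\eta(\cdot/r)$, where $\eta\in C_c^\infty(\R^2)$.
\end{itemize}
Both $U$ and $U_r$ take values in a compact convex set on which $B_1\ge c_0$. If $f=f(U)$ is a smooth function on this set, such as $z$, $\rho$, $c$ or $m$, we put $f_r=f(U_r)$. By \eqref{incr} and the chain rule, for $j\ge1$,
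\begin{equation}\label{moll}
\begin{gathered}
\|f-f_r\|_4\lesssim r^\theta,\qquad\|\nabla^jf_r\|_4\lesssim r^{\theta-j},\qquad\|\nabla^jf_r\|_\infty\lesssim r^{-j},\\
\|p-p_r\|_2+r\|\nabla p_r\|_2\lesssim r^{2\theta}.
\end{gathered}
\end{equation}
We use these bounds and H\"older's inequality without further comment. The operators $\cG_r$ and $\cT_r$ are defined by \eqref{ops} with coefficients $\rho_r,c_r,m_r$.

\begin{lemma}\label{commutator}
We have $\|\cD z_r\|_2+\|\cT z_r\|_2\lesssim r^{2\theta-1}$.
\end{lemma}

\begin{proof}
Let $\phi_r$ be the mollifier in $y$. For a bounded divergence-free vector field $b$ in $Q$ and a function $g$,
\begin{align*}
\phi_r*\ddiv(bg)&=\int\nabla\phi_r(h)\cdot b(y-h)\,\delta_{-h}g\,dh,\\
b\cn(\phi_r*g)-\phi_r*\ddiv(bg)&=-\int\nabla\phi_r(h)\cdot\delta_{-h}b\ \delta_{-h}g\,dh .
\end{align*}
By \eqref{compat} we may take $b=(\rho,m-1,0)$, $(0,\rho,-c)$ or $(0,0,1)$. With $g$ a component of $z$, the second identity shows that $\cD z_r$ and $\cT z_r$ differ by $O(r^{2\theta-1})$ in $L^2$ from the mollifications of $\cD z=0$ and $\cT z=-\cG p$. With $g=p$, the first identity bounds the mollification of $\cG p$ by the same quantity.
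\end{proof}

\section{Estimates: The Pressure Force}\label{sec:force}

The unit tangent and unit normal of the field lines at scale $r$ are
\[
\tau_r=\kappa_r(1,c_r),\qquad n_r=\kappa_r(-c_r,1),\qquad\kappa_r=(1+c_r^2)^{-1/2}.
\]

\subsection{Two basic bounds and the normal force}

\begin{lemma}\label{basic}
For test functions $w$ and $\beta$ for which the right-hand sides are finite, with $w\in H^1$ in \eqref{E2},
\begin{align}
|\langle F,w\rangle|&\lesssim r^{\theta-1}\|w\|_{4/3,r},\label{E1}\\
|\langle F-\cG p_r,w\rangle|&\lesssim r^{2\theta}\|\cD w\|_2,\label{E2}\\
|\langle F,\beta n_r\rangle|&\lesssim r^{2\theta-1}\sum_{j=0}^2r^j\|\partial_\sigma^j\beta\|_2.\label{E3}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from
\begin{equation}\label{split}
\langle F,w\rangle=\int(z-z_r)\cdot\cT w-\int\cT z_r\cdot w,
\end{equation}
and the second from $\langle F-\cG p_r,w\rangle=-\int(p-p_r)\,\cD w$.

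For \eqref{E3}, let $N$ denote the sum on the right. We may assume that $\beta$ is smooth. We may also absorb the factor $\kappa_r$ into $\beta$, which changes $N$ by a bounded factor. Let $\omega$ be the mollifier in $\psi$, and let $\Omega$ be the bounded, compactly supported primitive of the Dirac mass minus $\omega$. Let $g$ be the convolution of $\beta$ with $\Omega(\cdot/r)$ in the variable $\psi$. Then
\begin{equation}\label{gbounds}
g_\psi=\beta-\beta^{(r)},\qquad\|\nabla g\|_2+r\|\nabla\partial_\sigma g\|_2\lesssim N.
\end{equation}
Therefore
\[
\beta\,(-c_r,1)=\cG_rg+w_0,\qquad w_0=\beta^{(r)}(-c_r,1)-(\rho_rg_x,0).
\]
Here $\|w_0\|_2+r\|\nabla w_0\|_2\lesssim N$. By \eqref{E2} and the bound on $\nabla p_r$, we get $|\langle F,w_0\rangle|\lesssim r^{2\theta-1}N$.

It remains to treat $w=\cG_rg$, for which we use \eqref{split}. The last term there is $O(r^{2\theta-1}N)$ by Lemma~\ref{commutator}. For the first term, write
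\[
\cT\cG_rg-\cG\cT_rg=(\cT-\cT_r)\cG_rg+[\cT_r,\cG_r]g+(\cG_r-\cG)\cT_rg .
\]
The commutator is a first-order operator with coefficients $O(|\nabla U_r|)$. Every second derivative of $g$ in the other two terms includes a $\sigma$-derivative. By \eqref{gbounds}, the right-hand side is thus $O(r^{\theta-1}N)$ in $L^{4/3}$, and its pairing with $z-z_r$ is $O(r^{2\theta-1}N)$. Finally, \eqref{weak} and Lemma~\ref{commutator} give
\[
\Bigl|\int(z-z_r)\cdot\cG\cT_rg\Bigr|=\Bigl|\int(\cD z_r)\,\cT_rg\Bigr|\lesssim r^{2\theta-1}N.\qedhere
\]
\end{proof}

\subsection{The tangential force}

\begin{lemma}\label{tangential}
Let $\alpha$ be a test function with $\partial_\sigma^j\alpha\in L^4$ for $j\le2$. Suppose that, for shifts $h$ in the $\psi$-direction,
\begin{equation}\label{alphahyp}
\|\delta_h\partial_\sigma^j\alpha\|_4\le A|h|^\theta\eps^{-j}\qquad(j\le2,\ |h|\le\eps).
\end{equation}
Then
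\[
|\langle F,\alpha\tau_\eps\rangle|\lesssim A\eps^{4\theta-1}+\eps^{2\theta-1}\|\alpha\|_{2,\eps}.
\]
\end{lemma}

\begin{proof}
Mollification preserves \eqref{alphahyp}, so we may assume that $\alpha$ is smooth. For dyadic scales $r=2^{-k}\eps$, set
\[
\tilde\alpha^r=\alpha-\alpha^{(r)},\qquad\Lambda_r=\langle F-\cG p_r,\ \tilde\alpha^r\tau_r\rangle .
\]
Since $\alpha$ is smooth, $\tilde\alpha^r=O(r)$ together with its derivatives. Hence $\Lambda_r\to0$ as $r\to0$, by \eqref{E1} and \eqref{moll}. We claim that, for $2r\le\eps$,
\begin{equation}\label{step}
|\Lambda_{2r}-\Lambda_r|\lesssim Ar^{4\theta-1}+r^{2\theta}\|\alpha_x\|_2 .
\end{equation}
Write $\Lambda_{2r}-\Lambda_r=I_1+I_2+I_3$, where
\begin{align*}
I_1&=\langle F-\cG p_r,\ (\alpha^{(r)}-\alpha^{(2r)})\tau_r\rangle,\\
I_2&=\langle F-\cG p_r,\ \tilde\alpha^{2r}(\tau_{2r}-\tau_r)\rangle,\\
I_3&=\int\tilde\alpha^{2r}\,\tau_{2r}\cdot\cG(p_r-p_{2r}).
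\end{align*}
By \eqref{alphahyp}, $\|\partial_\sigma^j\tilde\alpha^{2r}\|_4\lesssim Ar^{\theta-j}$ for $j\le2$. We shall also use the identity
\begin{equation}\label{tang}
\tau_r\cdot\cG q=\kappa_r\bigl(\rho q_x+(c_r-c)q_\psi\bigr),
\end{equation}
in which the transverse derivative has a small coefficient.

\emph{1. The term $I_1$.} The function $f=\alpha^{(r)}-\alpha^{(2r)}$ satisfies $\|f\|_4+r\|f_\psi\|_4\lesssim Ar^\theta$ and $\|f_x\|_2\lesssim\|\alpha_x\|_2$. Since $\cD(f\tau_r)=\tau_r\cdot\cG f+f\,\cD\tau_r$, the identity \eqref{tang} gives
\[
\|\cD(f\tau_r)\|_2\lesssim Ar^{2\theta-1}+\|\alpha_x\|_2 .
\]
Now apply \eqref{E2}.

\emph{2. The term $I_2$.} Both tangents are unit vectors, so
\[
\tau_{2r}-\tau_r=b_1n_r+b_2\tau_r,\qquad b_1=(\tau_{2r}-\tau_r)\cdot n_r,\qquad b_2=-\tfrac12|\tau_{2r}-\tau_r|^2 .
\]
For $j\ge0$ we have $\|\nabla^jb_1\|_4\lesssim r^{\theta-j}$ and $\|\nabla^jb_2\|_2\lesssim r^{2\theta-j}$. Using \eqref{E3}, \eqref{E1} and \eqref{moll}, respectively,
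\begin{align*}
|\langle F,\tilde\alpha^{2r}b_1n_r\rangle|&\lesssim r^{2\theta-1}\cdot Ar^{2\theta},\\
|\langle F,\tilde\alpha^{2r}b_2\tau_r\rangle|&\lesssim r^{\theta-1}\cdot Ar^{3\theta},\\
|\langle\cG p_r,\tilde\alpha^{2r}(\tau_{2r}-\tau_r)\rangle|&\lesssim r^{2\theta-1}\cdot Ar^{2\theta}.
\end{align*}

\emph{3. The term $I_3$.} Put $q=p_r-p_{2r}$, so that $\|q\|_2+r\|\nabla q\|_2\lesssim r^{2\theta}$. By \eqref{tang}, the integrand differs from $\tilde\alpha^{2r}\kappa_{2r}\rho_{2r}q_x$ by $O(|\tilde\alpha^{2r}|\,|U-U_{2r}|\,|\nabla q|)$. This error has integral $O(Ar^{4\theta-1})$. Integrating by parts in $x$,
\[
\Bigl|\int\tilde\alpha^{2r}\kappa_{2r}\rho_{2r}q_x\Bigr|\lesssim r^{2\theta}\bigl(\|\alpha_x\|_2+Ar^{2\theta-1}\bigr).
\]

This proves \eqref{step}. As $\theta>1/4$, summation over $r$ yields $|\Lambda_\eps|\lesssim A\eps^{4\theta-1}+\eps^{2\theta}\|\alpha_x\|_2$. To conclude, write
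\[
\langle F,\alpha\tau_\eps\rangle=\Lambda_\eps+\langle\cG p_\eps,\alpha\tau_\eps\rangle+\langle F-\cG p_\eps,\alpha^{(\eps)}\tau_\eps\rangle .
\]
The last two terms are $O(\eps^{2\theta-1}\|\alpha\|_{2,\eps})$ by \eqref{moll} and \eqref{E2}.
\end{proof}

\subsection{The full force}

\begin{proposition}[Pressure force on field lines]\label{force}
For every $\eta\in C_c^\infty(\R^2)$ we have, on compact subsets of $Q$,
\begin{equation}\label{Fbound}
\|\eta_\eps\star F\|_2+\|\nabla(\eta_\eps\star p)\|_2\lesssim\eps^{2\theta-1}.
\end{equation}
Moreover, every test field $w$ with $w,\partial_\sigma w\in L^2$ satisfies
\begin{equation}\label{Fdual}
|\langle F,w\rangle|\lesssim\eps^{2\theta-1}\|w\|_{2,\eps}.
\end{equation}
\end{proposition}

\begin{proof}
The function
\[
\Phi=\eta_\eps\star F=-\partial_t\eta_\eps\star(\rho z)-\partial_x\eta_\eps\star\bigl((m-1)z\bigr)
\]
satisfies $\|\Phi\|_\infty\lesssim\eps^{-1}$ and $\|\delta_h\Phi\|_4\lesssim\eps^{-1}|h|^\theta$. Take a smooth cutoff $0\le\chi\le1$ and let $\check\eta(\sigma)=\eta(-\sigma)$. Put
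\[
X=\|\chi\Phi\|_2,\qquad w=\check\eta_\eps\star(\chi^2\Phi),
\]
so that $\langle F,w\rangle=X^2$. For each $j$,
\[
\eps^j\|\partial_\sigma^jw\|_2\lesssim X,\qquad\eps^j\|\partial_\sigma^jw\|_\infty\lesssim\eps^{-1},\qquad\eps^j\|\delta_h\partial_\sigma^jw\|_4\lesssim\eps^{-1}|h|^\theta .
\]
Decompose $w=\alpha\tau_\eps+\beta n_\eps$. For $|h|\le\eps$ we have
\[
\|\delta_h\partial_\sigma^j\tau_\eps\|_4\lesssim|h|\eps^{\theta-1-j}\le|h|^\theta\eps^{-j}.
\]
Hence $\alpha=w\cdot\tau_\eps$ satisfies \eqref{alphahyp} with $A\lesssim\eps^{-1}$. Lemma~\ref{tangential} and \eqref{E3} now give
\[
X^2\lesssim\eps^{4\theta-2}+\eps^{2\theta-1}X .
\]
Since $X$ is finite, $X\lesssim\eps^{2\theta-1}$. This also bounds $\partial_\psi(\eta_\eps\star p)=\eta_\eps\star F_2$. The $\sigma$-derivatives of $\eta_\eps\star p$ are bounded by \eqref{incr}, and \eqref{Fbound} follows.

For \eqref{Fdual}, take $\int\eta=1$ and expand over dyadic scales:
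\[
w=\eta_\eps\star\eta_\eps\star w+\sum_{r\le\eps}(\eta_{r/2}+\eta_r)\star(\eta_{r/2}-\eta_r)\star w .
\]
The series converges in $L^2$ together with its first $\sigma$-derivatives. In each term we move the first convolution onto $F$ and apply \eqref{Fbound}. Since $\|(\eta_{r/2}-\eta_r)\star w\|_2\lesssim r\|\partial_\sigma w\|_2$, the sum is $O(\eps^{2\theta}\|\partial_\sigma w\|_2)$.
\end{proof}

\section{Estimates: The Energy Flux}\label{sec:flux}

Fix $\chi\in C_c^\infty(Q)$. For $a\in\R^2$ we write $f^a(\sigma,\psi)=f(\sigma+a,\psi)$.

\subsection{The filter along field lines}
For almost every $\psi$, the identity $\rho_t+m_x=0$ holds on the corresponding slice of $Q$. On that slice there is a Lipschitz function $s$ with $s_x=\rho$ and $s_t=-m$. The map $\Sigma=(t,s)$ is bi-Lipschitz, uniformly in $\psi$, and its differential is
\[
\mathsf M(U)a=(a_1,\ \rho a_2-ma_1).
\]
In the variables $(t,s)$ we have
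\begin{equation}\label{straight}
\rho\,d\sigma=dt\,ds,\qquad\rho^{-1}\cT=\partial_t-\partial_s .
\end{equation}
Let $K$ be a smooth even mollifier on $\R^2$. On each slice, let $\cS$ be convolution with $K_\eps$ in the variables $(t,s)$:
\[
\cS f(\sigma)=\int K_\eps\bigl(\Sigma(\sigma')-\Sigma(\sigma)\bigr)f(\sigma')\rho(\sigma')\,d\sigma'.
\]
By \eqref{straight}, $\cS$ is symmetric for the measure $\rho\,d\sigma$ and commutes with $\rho^{-1}\cT$. The field
\[
w_\eps=\cS(\chi\,\cS z)
\]
is Lipschitz in $\sigma$, uniformly in $\psi$, and may therefore be paired with $F$. We obtain
\begin{equation}\label{energy}
\langle F,w_\eps\rangle=\int\cS z\cdot\cT(\chi\,\cS z)=\frac12\int|\cS z|^2\,\cT\chi\ \longrightarrow\ \frac12\int|z|^2\,\cT\chi
\end{equation}
as $\eps\to0$. The rest of this section computes the limit of $\langle F,w_\eps\rangle$ in terms of the pressure.

\subsection{Freezing the coefficients}
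The operator $\cS^2$ is convolution in $(t,s)$ with $K'_\eps$, where $K'=K*K$. Its frozen kernel is
\[
k_a(y)=\rho_\eps(y)\,K'_\eps\bigl(\mathsf M(U_\eps(y))a\bigr).
\]
This kernel is even in $a$, is supported in $|a|\le C\eps$, and satisfies $\int k_a\,da=1$. Define
\[
\tilde w=\chi\int k_a\,z^a\,da .
\]

\begin{lemma}\label{freeze}
We have $\|w_\eps-\tilde w\|_{2,\eps}\lesssim\eps^{2\theta}$. Moreover, for every $j\ge0$ and every $h\in\R^3$ with $|h|\le\eps$,
\begin{equation}\label{wtilde}
\|\delta_h\partial_\sigma^j\tilde w\|_4\lesssim|h|^\theta\eps^{-j},\qquad\|\partial_\sigma^{j+1}\tilde w\|_4\lesssim\eps^{\theta-1-j}.
\end{equation}
\end{lemma}

\begin{proof}
The commutator $w_\eps-\chi\cS^2z=[\cS,\chi]\cS z$ is $O(\eps)$, and its first $\sigma$-derivatives are bounded. It is thus negligible, and we compare the kernels
\[
\mathsf k(\sigma,\sigma')=\rho(\sigma')K'_\eps\bigl(\Sigma(\sigma')-\Sigma(\sigma)\bigr),\qquad\mathsf k^0(\sigma,\sigma')=k_{\sigma'-\sigma}(\sigma).
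\]
Write $a=\sigma'-\sigma$. Almost everywhere, $\Sigma(\sigma')-\Sigma(\sigma)=\int_0^1\mathsf M(U^{ua})a\,du$. Differentiating in $\sigma$ at fixed $\sigma'$,
\begin{align*}
\partial_\sigma\mathsf k&=-\rho(\sigma')\,\nabla K'_\eps\bigl(\Sigma(\sigma')-\Sigma(\sigma)\bigr)\,\mathsf M(U),\\
\partial_\sigma\mathsf k^0&=-\rho_\eps\,\nabla K'_\eps\bigl(\mathsf M(U_\eps)a\bigr)\,\mathsf M(U_\eps)+O(\eps^{-2}|\nabla U_\eps|).
\end{align*}
It follows that $|\mathsf k-\mathsf k^0|+\eps|\partial_\sigma(\mathsf k-\mathsf k^0)|\lesssim\eps^{-2}\,\Xi_a\,\mathbf 1_{|a|\le C\eps}$, where
\[
\Xi_a=|U-U_\eps|+|U^a-U_\eps|+\int_0^1|U^{ua}-U_\eps|\,du+\eps|\nabla U_\eps|,\qquad\|\Xi_a\|_4\lesssim\eps^\theta .
\]
Both kernels have integral one in $\sigma'$. Hence, for $j=0,1$,
\[
\partial_\sigma^j\Bigl(\cS^2z-\int k_az^a\,da\Bigr)=\int\partial_\sigma^j(\mathsf k-\mathsf k^0)\,(z^a-z)\,da ,
\]
and the right-hand side is $O(\eps^{2\theta-j})$ in $L^2$. This proves the first claim.

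Next, $\partial_\sigma^j\tilde w=\int k_a^j\,z^a\,da$ with $k_a^j=(\partial_\sigma-\partial_a)^j(\chi k_a)$. By \eqref{moll},
\[
\|k_a^j\|_\infty\lesssim\eps^{-2-j},\qquad\|\nabla k_a^j\|_4\lesssim\eps^{-2-j}\eps^{\theta-1}.
\]
Together with \eqref{incr}, this gives the first bound in \eqref{wtilde}. The second follows from the first and the identity
\[
\eps\,\partial_ef=\delta_{\eps e}f-\int_0^\eps\delta_{ue}\partial_ef\,du,
\]
applied to $f=\partial_\sigma^j\tilde w$ and a unit vector $e$ in the $\sigma$-plane.
\end{proof}

\subsection{The coarse pressure}
The next lemma says that $\tilde w-\chi z$ is divergence-free up to a quadratic error.

\begin{lemma}\label{coarse}
For $q\in H^1_{\rm loc}(Q)$,
\[
\Bigl|\int\cG q\cdot(\tilde w-\chi z)\Bigr|\lesssim\eps^{2\theta}\|\nabla q\|_2 .
\]
\end{lemma}

\begin{proof}
Since $k_a$ is even with integral one,
\[
\tilde w-\chi z=\frac12\int\chi k_a\,(z^a+z^{-a}-2z)\,da .
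\]
Fix $|a|\le C\eps$, and put $k=\eps^2\chi k_a$ and $Y=z-z^{-a}$. Then $|k|+\eps|\nabla k|\lesssim1$, $\|\nabla k\|_4\lesssim\eps^{\theta-1}$ and $\|Y\|_4\lesssim\eps^\theta$. It suffices to bound
\[
\int k\,\cG q\cdot(Y^a-Y)=\int\bigl((k\,\cG q)^{-a}-k\,\cG q\bigr)\cdot Y .
\]
Let $\cG^{-a}$ and $\cD^{-a}$ be the operators with translated coefficients. Set $g=k\,(q^{-a}-q)$, so that $\|g\|_2+\eps\|\nabla g\|_2\lesssim\eps\|\nabla q\|_2$. The difference
\[
(k\,\cG q)^{-a}-k\,\cG q-\cG g=(k^{-a}\cG^{-a}-k\,\cG)q^{-a}-(q^{-a}-q)\,\cG k
\]
is $O(\eps^\theta\|\nabla q\|_2)$ in $L^{4/3}$, so its pairing with $Y$ obeys the required bound.

It remains to estimate $\int\cG g\cdot Y$. By \eqref{weak}, both $\int\cG g\cdot z$ and $\int\cG^{-a}g\cdot z^{-a}$ vanish. Hence
\begin{align*}
\int\cG g\cdot Y&=\int(\cG^{-a}-\cG)g\cdot z^{-a}\\
&=\int(\cG^{-a}-\cG)g\cdot(z^{-a}-z_\eps)-\int g\,(\cD^{-a}-\cD)z_\eps .
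\end{align*}
This is $O(\eps^{2\theta}\|\nabla g\|_2+\eps^{2\theta-1}\|g\|_2)=O(\eps^{2\theta}\|\nabla q\|_2)$.
\end{proof}

\subsection{The fine pressure}
Set $r_0=\eps^{4\theta}<\eps$. For $r\le r_0$ we have $r/\eps\le r^{1-1/(4\theta)}$. There is thus an integer $M\ge1$, depending only on $\theta$, such that
\begin{equation}\label{M}
(r/\eps)^M\le r^\theta\qquad(r\le r_0).
\end{equation}
Choose $\eta\in C_c^\infty(\R^2)$ with integral one and vanishing moments of orders $1,\dots,M$. Put $P_r=\eta_r\star p$.

\begin{lemma}\label{fine}
We have $|\langle F-\cG P_{r_0},\tilde w\rangle|\lesssim r_0^{4\theta-1}$.
\end{lemma}

\begin{proof}
We use only the bounds \eqref{wtilde}, which are preserved by mollification in $\psi$. We may therefore assume $\tilde w\in H^1$. Then
\[
\langle F,\tilde w\rangle=-\int p\,\cD\tilde w=\lim_{r\to0}\int\cG P_r\cdot\tilde w .
\]
It suffices to prove, for dyadic $r\le r_0$ and $q=P_{r/2}-P_r$, that
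\begin{equation}\label{band}
\Bigl|\int\cG q\cdot\tilde w\Bigr|\lesssim r^{4\theta-1}.
\end{equation}

The kernel $\eta_{1/2}-\eta$ has vanishing moments of orders $0,\dots,M$. It is consequently a sum $\sum_{|\beta|=M}\partial^\beta\vartheta^\beta$ with $\vartheta^\beta\in C_c^\infty(\R^2)$ of mean zero. Thus
\[
q=r^M\sum_{|\beta|=M}\partial_\sigma^\beta q^\beta,\qquad q^\beta=\vartheta^\beta_r\star p .
\]
By \eqref{incr} and Proposition~\ref{force}, the functions $q$, $q^\beta$, $r\nabla q$ and $r\nabla q^\beta$ are all $O(r^{2\theta})$ in $L^2$. Now write
\[
\int\cG q\cdot\tilde w=\int\cG q\cdot(\tilde w-\tilde w^{(r)})-\int q\,\cD\tilde w^{(r)}.
\]
The right-hand side is a finite sum of integrals $\pm\int H\,f\,G$ with $f\in\{1,\rho,c\}$. Here $(H,G)$ consists of components of one of the pairs
\[
\bigl(r\nabla q,\ r^{-1}(\tilde w-\tilde w^{(r)})\bigr),\qquad\bigl(q,\ \nabla\tilde w^{(r)}\bigr).
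\]
In both cases $H=r^M\sum_\beta\partial_\sigma^\beta H^\beta$, and by \eqref{wtilde}
\[
\|H\|_2+\|H^\beta\|_2\lesssim r^{2\theta},\qquad\|\partial_\sigma^jG\|_4\lesssim r^{\theta-1}\eps^{-j}.
\]
Replacing $f$ by $f_r$ costs $O(r^{4\theta-1})$. In the remaining integral we integrate by parts $M$ times in $\sigma$. In Leibniz' rule, either some derivative falls on $f_r$ or all of them fall on $G$. Therefore
\[
\Bigl|\int H\,f_r\,G\Bigr|\lesssim r^{2\theta}\,r^M\|\partial_\sigma^M(f_rG)\|_2\lesssim r^{3\theta-1}\bigl(r^\theta+(r/\eps)^M\bigr).
\]
By \eqref{M}, this proves \eqref{band}.
\end{proof}

\section{Passage to the Limit}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{besov}]
Decompose
\begin{align*}
\langle F,w_\eps\rangle={}&\langle F,w_\eps-\tilde w\rangle+\langle F-\cG P_{r_0},\tilde w\rangle\\
&+\int\cG P_{r_0}\cdot(\tilde w-\chi z)+\int\cG P_{r_0}\cdot\chi z .
\end{align*}
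The first term is $O(\eps^{4\theta-1})$ by \eqref{Fdual} and Lemma~\ref{freeze}. The second is $O(r_0^{4\theta-1})$ by Lemma~\ref{fine}. By Lemma~\ref{coarse} and \eqref{Fbound}, the third is
\[
O(\eps^{2\theta}r_0^{2\theta-1})=O(\eps^{2\theta(4\theta-1)}).
\]
All three tend to zero. Applying \eqref{weak} with $q=\chi P_{r_0}$ shows that the fourth equals $-\int P_{r_0}\,z\cdot\cG\chi$, which converges to $-\int p\,z\cdot\cG\chi$. Comparison with \eqref{energy} proves \eqref{goal}, and the same argument applies to $z^-$.

Thus $D^\pm$ vanish near every point at which $B$ is locally a guide field. If this is every point, we test with functions of time and use the continuity from Lemma~\ref{spacetime}. We find that $\int|z^\pm|^2\,dx$ are constant on $[0,T]$. Hence so are $\mathcal E$ and $\mathcal H^\times$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\gamma<1$. The bound \eqref{S4} holds with $\zeta=4\gamma$. A continuous field is a guide field near each point at which it is nonzero.
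\end{proof}

\begin{proof}[Proof of Corollary~\ref{nulls}]
Let $d_0$ be the upper box dimension of $\{B=0\}$, and choose $0<\gamma'<\gamma$ and $d'$ with $d_0<d'<2+\gamma'$. The product $z^+\otimes z^-$ lies in $C^{\gamma'}_tC^{\gamma-\gamma'}_x\cap L^\infty_tC^\gamma_x$, so Schauder estimates give $p\in C^{\gamma'}$ in space-time. Hence $D^\pm=-\ddiv_{t,x}J^\pm$ with $J^\pm\in C^{\gamma'}$.

Split a test function $\chi$ by a smooth partition of unity $\phi_i$ subordinate to a grid of mesh $r$. By Theorem~\ref{main}, only the $O(r^{-d'})$ pieces whose support meets $\{B=0\}$ contribute to $\langle D^\pm,\chi\rangle$. For each of them we may subtract a constant from $J^\pm$, which gives $|\int J^\pm\cn_{t,x}(\chi\phi_i)|\lesssim r^{2+\gamma'}$. Now let $r\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{limit}]
The equations bound the time derivatives in $L^\infty_tH^{-2}_x$. Together with \eqref{S4}, this shows that every subsequence has a further subsequence converging in $L^2_{t,x}$, and weakly in $L^2_x$ uniformly in time. The limit satisfies the hypotheses of Theorem~\ref{besov} with a global guide field, so $\mathcal E(T)=\mathcal E(0)$. The energies $\mathcal E_n$ of the approximations satisfy $\mathcal E_n(0)\to\mathcal E(0)$ and $\liminf\mathcal E_n(T)\ge\mathcal E(T)$. Twice the dissipation equals $\mathcal E_n(0)-\mathcal E_n(T)$, and therefore tends to zero.
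\end{proof}

\begin{remark}
Theorem~\ref{besov} also holds for bounded solutions on $\T^3$ that are independent of $x_3$, provided that $(B_1,B_2)$ is a guide field. Indeed, the horizontal components solve the planar system. The vertical component satisfies $\cT z_3^+=0$, so \eqref{energy} with $z_3^+$ in place of $z$ gives $\cT|z_3^+|^2=0$; the same applies to $z_3^-$. In the three-dimensional solutions of \cite{MNY}, by contrast, $B$ points in the direction of symmetry.
\end{remark}

\section{Critical Balance}\label{sec:balance}

\begin{proof}[Proof of Theorem~\ref{balance}]
We treat $D^+$, the other sign being symmetric. We start from the Duchon--Robert formula \cite{DR}, in its MHD form \cite{Ga}. It states that, for bounded weak solutions,
\begin{equation}\label{DR}
D^+=\lim_{\ell\to0}\frac14\int\nabla\varphi_\ell(h)\cdot\delta_hz^-\,|\delta_hz^+|^2\,dh
\end{equation}
in distributions. Set $r=L^{1/(1-\gamma)}$. Since $a\ge1-\gamma$, we have $r=o(\ell)$ and $L\ell^\gamma=o(\ell)$. In this section a subscript $r$ denotes mollification in physical space. Thus $\|z_r^\pm-z^\pm\|_\infty\lesssim r^\gamma$ and $\|\nabla z_r^\pm\|_\infty\lesssim1/L$.

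\emph{1. The mollified equations.} We have $\|\Delta_kp\|_\infty\lesssim2^{-2k\gamma}$. To see this, use the decomposition of $p$ in Lemma~\ref{spacetime}. Only the terms $p^j$ with $j\ge k-C$ contribute to $\Delta_kp$, and \eqref{Pi} holds for $\Delta_k\Pi$ with all norms in $L^\infty$. Hence $\|\nabla p_r\|_\infty\lesssim r^{2\gamma-1}$. The commutator estimate of \cite{CET} then yields
\begin{equation}\label{molleq}
\|\partial_tz_r^\pm+z_r^\mp\cn z_r^\pm\|_\infty\lesssim r^{2\gamma-1}=r^\gamma/L .
\end{equation}

\emph{2. Characteristics and field lines.} Let $X_s^\pm$ be the space-time flows of $\partial_t+z_r^\pm\cn$, and let $\Gamma^r_s$ be the flow of $B_r$ at fixed time. We regard $\Gamma_s$ and $\Gamma_s^r$ as maps of space-time that preserve $t$. Throughout, $|s|\le L/2$. By \eqref{molleq},
\begin{equation}\label{frozen}
z^\pm\circ X_s^\mp=z^\pm+O(r^\gamma).
\end{equation}
We claim that also
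\begin{equation}\label{alongB}
z^-\circ X_s^-=z^-\circ\Gamma_{-2s}+O(r^\gamma).
\end{equation}
The vector $u=B_r\circ X_s^+-(D_xX_s^+)B_r$ vanishes at $s=0$ and solves
\[
\dot u=(\nabla z_r^+\circ X_s^+)\,u+\bigl(\partial_tB_r+v_r\cn B_r-B_r\cn v_r\bigr)\circ X_s^+ .
\]
The source is half the difference of the two expressions in \eqref{molleq}. Gronwall's inequality therefore gives $u=O(r^\gamma)$. It follows that $Y_s=X_s^+\circ\Gamma^r_{-2s}$ satisfies
\[
\dot Y_s=(1,z_r^+-2B_r)(Y_s)+O(r^\gamma)=(1,z_r^-)(Y_s)+O(r^\gamma).
\]
Applying Gronwall's inequality again, $|Y_s-X_s^-|\lesssim Lr^\gamma=r$. In the same way, $|\Gamma_{-2s}-\Gamma^r_{-2s}|\lesssim r$. Now \eqref{frozen} and H\"older continuity give
\[
z^-\circ X_s^-=z^-\circ Y_s+O(r^\gamma)=z^-\circ\Gamma^r_{-2s}+O(r^\gamma)=z^-\circ\Gamma_{-2s}+O(r^\gamma),
\]
which is \eqref{alongB}.

\emph{3. Change of variables.} Test the integral in \eqref{DR} with $\chi\in C_c^\infty(\T^d\times(0,T))$. The result is
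\[
\frac14\iiint\chi(t,x)\,\nabla\varphi_\ell(x'-x)\cdot\bigl(z^-(t,x')-z^-(t,x)\bigr)\,|z^+(t,x')-z^+(t,x)|^2\,dx'dx\,dt .
\]
Move both points $(t,x)$ and $(t,x')$ by $X_s^-$. This substitution preserves the measure. On the support of the integrand it changes $x'-x$ by $O(L\ell^\gamma)=o(\ell)$, because $z_r^-$ is uniformly bounded in $C^\gamma$. Restoring the original arguments of $\chi$ and $\nabla\varphi_\ell$ costs $O(L\ell^{3\gamma-1})$ and $O(L\ell^{4\gamma-2})$, respectively. Applying \eqref{frozen} and \eqref{alongB} to the increments costs $O(r^\gamma\ell^{2\gamma-1})$. We arrive at the same integral with $z^-\circ\Gamma_{-2s}$ in place of $z^-$.

Since $a\ge2-4\gamma$, the total error is at most a constant times
\[
L\ell^{-a}+(L\ell^{-a})^{\gamma/(1-\gamma)},
\]
which tends to zero uniformly in $s$. Averaging over $|s|\le L/2$ proves \eqref{avlaw}. Finally, \eqref{avlaw} implies
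\[
|\langle D^+,\chi\rangle|\lesssim\|\chi\|_\infty\liminf_{\ell\to0}\ \ell^{2\gamma-1}\sup_{|h|\le\ell}\|\delta_h\cA_Lz^-\|_{L^1},
\]
and \eqref{coherence} follows.
\end{proof}

\end{document}
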